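# A Sharp Computational Phase Transition for Low-Rank Tensor Estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of an order-$d$ tensor of dimension $p$ and Tucker rank $r$ in Gaussian noise. Efficient methods are believed to need singular values $\lambda$ of order $p^{d/4}$. At rank one this scale contains no sharp threshold, since more polynomial time buys any constant factor. We show that a sharp threshold appears as soon as the rank grows, and that it is located at

$$\lambda^2=\theta_d\,p^{d/2},\qquad \theta_d=\sqrt{(d-1)^{d-1}/d^{\,d}}.$$

Above it, a new algorithm with $O(p^{d+1})$ operations recovers the singular subspaces for every core tensor and every $r=o(p)$. It attains the minimax rate when $r=o(\sqrt p)$. Below it, for a generic core and $1\ll r\ll p$, no polynomial of degree up to a constant multiple of $r$ has asymptotically smaller risk than the zero estimator. The algorithm extends, with the same constant, to tensor regression and to Poisson and binomial tensor PCA.

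## 1. Introduction

Low Tucker rank is a basic structural assumption for multiway data. Han, Willett and Zhang [9] showed that, in a broad family of models, gradient descent reaches the minimax rate once it has a warm start. The known efficient ways of finding that start require far more signal than is statistically necessary. The main question left by their theory is therefore where efficient estimation begins.

### 1.1. The Computational Threshold

Consider $\mathcal Y=\mathcal X+\mathcal Z$, where $\mathcal Z$ has independent standard Gaussian entries and the unfoldings of $\mathcal X$ have $r$ nonzero singular values of size $\lambda$. For order three and $r\le\sqrt p$, estimation is statistically possible once $\lambda^2\gtrsim p$, while known efficient methods need $\lambda^2\gtrsim p^{3/2}$ [23].

For rank one, every fixed multiple of $p^{3/2}$ is reachable in polynomial time [10, 14], so there is no critical value to find. We show that this behavior disappears when the rank grows. The problem then has a first-order phase transition, and unfolding does not reach it. Table 1 summarizes the case $d=3$.

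| Result | Signal strength $\lambda^2$ | Conclusion |
|---|---|---|
| Gradient descent [9] | $\ge Cp^{3/2}r^{1/2}$ | minimax rate |
| Orthogonal iteration [23] | $\ge Cp^{3/2}$ | minimax rate |
| Unfolding, fixed rank [1, 12] | $>p^{3/2}$ | nonzero correlation |
| **Theorem 3.1** | $>\frac{2}{3\sqrt3}\,p^{3/2}$ | **recovery; minimax rate if $r=o(\sqrt p)$** |
| **Theorem 3.2**, $r\to\infty$ | $<\frac{2}{3\sqrt3}\,p^{3/2}$ | **all polynomials of degree $\le cr$ fail** |
| Hypergraphic planted clique [23] | $\le p^{3/2-c}$ | conditional hardness |

*Table 1. Known and new results for order-three tensor PCA. The result of [9] also allows heteroskedastic sub-Gaussian noise.*

Both theorems are unconditional. The lower bound concerns polynomials of bounded degree, and it is not a statement about all polynomial-time algorithms.

### 1.2. Related Literature

The closest results on Tucker estimation are those of Zhang and Xia [23] and of [9]. They determine the exponent of $p$, with lower bounds that use rank-one signals. The exact threshold of unfolding is known for fixed rank [1, 12]. The smooth trade-off between time and signal at rank one is studied in [22, 10, 14]. To our knowledge, no sharp computational threshold was known for Tucker models of growing rank.

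Our lower bound starts from the cumulant inequality of Schramm and Wein [18]. Sharp low-degree estimation thresholds for graph and matrix models were obtained by Sohn and Wein [19], and Fu and Sohn [6] treat planted hypergraphs and tensor PCA. Kunisky, Moore and Wein [11] analyze rank-one tensor PCA through tensor networks. Luo and Zhang [15] give a low-degree detection bound for tensor regression. Low-degree lower bounds are standard evidence of hardness, although the general heuristic has counterexamples [3].

The graphs that determine our constant are the *melonic* graphs of random tensor theory. Their dominance and their Fuss–Catalan enumeration go back to [2]; see also [8]. Here the large parameter that selects them is the rank of the signal. Our norm bound for networks follows an idea of Mingo and Speicher [16], and debiasing with imaginary noise is due to Stefanski [20].

### 1.3. Organization of the Paper

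Section 2 sets up the model. Section 3 presents the algorithm, the two main theorems and a sketch of their proofs. Section 4 applies the algorithm to other tensor models, and Section 5 discusses what remains open. Complete proofs are in Appendices A–D.

## 2. Tensor Estimation Model

### 2.1. Notation and Preliminaries

The order $d\ge3$ is fixed and $p\to\infty$. We write $\|\cdot\|$ and $\|\cdot\|_F$ for the spectral and Frobenius norms, and $\mathcal M_k(\mathcal T)$ for the mode-$k$ unfolding of a tensor $\mathcal T$. Constants $C,c$ may depend on $d$.

A *flattening* groups the modes into two nonempty sets, and $\bar\lambda(\mathcal T)$ is the largest spectral norm of a flattening. For $d=3$ the flattenings are just the three unfoldings. If $\mathcal X$ has Tucker rank $(r,\dots,r)$, then $P_k$ is the projector onto the column space of $\mathcal M_k(\mathcal X)$, and $\underline\lambda(\mathcal X)=\min_k\sigma_r(\mathcal M_k(\mathcal X))$. Note that $\|\mathcal X\|_F^2\le r\bar\lambda(\mathcal X)^2$.

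The Fuss–Catalan numbers and their generating function are

$$a_\ell=\frac1{(d-1)\ell+1}\binom{d\ell}{\ell},\qquad g(z)=\sum_{\ell\ge0}a_\ell z^\ell .$$

The series $g$ is the solution of $g=1+zg^d$, or equivalently of $g=1/(1-zg^{d-1})$ [7, Section 7.5]. We have $a_\ell\le\theta_d^{-2\ell}$, the radius of convergence is $\theta_d^2$, and $g(\theta_d^2)=d/(d-1)$.

### 2.2. Tucker Tensor PCA

We observe $\mathcal Y=\mathcal X+\mathcal Z\in(\mathbb R^p)^{\otimes d}$, where $\mathcal Z$ has i.i.d. $N(0,1)$ entries. The upper bound holds uniformly over the class

$$\mathcal F(\theta,K)=\big\{\mathcal X \text{ of Tucker rank }(r,\dots,r):\ \underline\lambda(\mathcal X)^2\ge\theta p^{d/2},\ \bar\lambda(\mathcal X)\le Kp^{d/4}\big\}.$$

The lower bound uses a generic tensor,

$$\mathcal X=s\,\mathcal S\times_1U_1\cdots\times_dU_d,\qquad s^2r^{d-1}=\theta p^{d/2}.\tag{2.1}$$

Here the core $\mathcal S\in(\mathbb R^r)^{\otimes d}$ has $N(0,1)$ entries, each $U_k\in\mathbb R^{p\times r}$ has $N(0,1/p)$ entries, and all entries are independent. Put $\Pi=U_1U_1^\top$.

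Suppose $r\to\infty$ and $r=o(p)$. Standard bounds on Gaussian singular values show that $\underline\lambda(\mathcal X)^2$ and $\bar\lambda(\mathcal X)^2$ both equal $(1+o_P(1))\theta p^{d/2}$, and that $\|\Pi-P_1\|=o_P(1)$. Also,

$$\mathbb E\|\mathcal X\|_F^2=\theta rp^{d/2},\qquad \mathbb E\|\Pi\|_F^2=(1+o(1))r.$$

## 3. Reweighted Unfolding

### 3.1. The Algorithm

Even below its own threshold, the Gram matrix of one unfolding carries weak information about that mode. We use this information to reweight the Gram matrices of the other modes, and iterate.

Given $\gamma>0$ and a depth $m$, set $B_k^{(0)}=I_p$ and

$$B_k^{(t+1)}(\mathcal T)=\sum_{j=0}^m\Big[\gamma\,\mathcal M_k(\mathcal T)\Big(\bigotimes_{l\ne k}B_l^{(t)}(\mathcal T)\Big)\mathcal M_k(\mathcal T)^\top\Big]^j.\tag{3.1}$$

Write $B_k=B_k^{(m)}$. This is a symmetric matrix polynomial whose degree $q$ depends only on $d$ and $m$. For complex $\mathcal T$ the transpose involves no conjugation.

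The scalar analogue of (3.1) is $g^{(0)}=1$ and $g^{(t+1)}(z)=\sum_{j=0}^m\big(z\,g^{(t)}(z)^{d-1}\big)^j$. Write $g_m=g^{(m)}$. As $m\to\infty$, $g_m(z)$ increases to $g(z)$, which is infinite for $z>\theta_d^2$.

**Algorithm 1.** The input is $\mathcal Y$, $r$, $m$ and $\theta>\theta_d$. Fix $\epsilon>0$ such that $\theta_0=(1-4\epsilon)\theta>\theta_d$, and set $\gamma=\theta_0p^{-d/2}$.

1. *Splitting.* Form independent copies $\mathcal Y_j=\sqrt{w_j}\,\mathcal X+\mathcal Z_j$ with $w=(1-4\epsilon,\epsilon,\epsilon,\epsilon,\epsilon)$. To do so, apply an orthogonal matrix with first column $(\sqrt{w_j})_j$ to $\mathcal Y$ and four fresh Gaussian tensors.
2. *Weights.* Let $\hat B_k$ be the average of $\operatorname{Re}B_k(\mathcal Y_1+\mathrm i\,\mathcal G)$ over $2^q$ independent standard Gaussian tensors $\mathcal G$.
3. *Subspaces.* Let $W_k$ be the Kronecker product over the modes $l\neq k$, with $\hat B_{k+1}$ in mode $k+1$ (modulo $d$) and identities elsewhere. Let $\hat U_k$ contain the top $r$ eigenvectors of the symmetric part of $\mathcal M_k(\mathcal Y_2)W_k\mathcal M_k(\mathcal Y_3)^\top$. Put $\hat P_k=\hat U_k\hat U_k^\top$.
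4. *Refinement.* Let $\check P_k$ project onto the top $r$ left singular vectors of $\mathcal M_k(\mathcal Y_4)\bigotimes_{l\ne k}\hat U_l$. Put $\hat{\mathcal X}=\epsilon^{-1/2}\mathcal Y_5\times_1\check P_1\cdots\times_d\check P_d$.

### 3.2. Theoretical Analysis

**Theorem 3.1 (Upper Bound).** *Fix $\theta>\theta_d$ and $\delta\in(0,1)$. There is a depth $m$ for which Algorithm 1 has the following guarantee. Let $K$ be fixed, $r=o(p)$, and $p$ sufficiently large. For every $\mathcal X\in\mathcal F(\theta,K)$, with probability at least $1-\delta$:*

*(a) $\max_k\|\hat P_k-P_k\|_F^2\le\delta r$;*

*(b) if $r=o(\sqrt p)$, then also $\|\hat{\mathcal X}-\mathcal X\|_F^2\le C_\epsilon(pr+r^d)$.*

*The algorithm uses $O(p^{d+1})$ arithmetic operations, with a constant depending on $d,\theta,\delta$.*

The rate in (b) is the minimax rate [9, Table 2].

For a matrix or tensor $T$ determined by the prior (2.1), let $\mathrm{MMSE}_D(T)$ be the infimum of $\mathbb E\|f(\mathcal Y)-T\|_F^2$ over all $f$ whose entries are polynomials of degree at most $D$.

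**Theorem 3.2 (Lower Bound).** *Fix $0<\theta<\theta_d$, and let $r\to\infty$ with $r=o(p)$. There is $c=c(d,\theta)>0$ such that, for all $D\le cr$,*

$$\mathrm{MMSE}_D(\mathcal X)\ \ge\ \mathbb E\|\mathcal X\|_F^2-\big(g(\theta^2)-1+o(1)\big)r^2,\tag{3.2}$$

$$\mathrm{MMSE}_D(\Pi)\ \ge\ \mathbb E\|\Pi\|_F^2-\big(g(\theta^2)+o(1)\big)\frac{r^2}{p}.\tag{3.3}$$

*If in addition $D\to\infty$, then (3.3) holds with equality.*

**Remark 3.1 (The transition).** Under (2.1), for $\theta<\theta_d$, polynomials of degree $cr$ explain only a vanishing fraction of $\mathcal X$ or $\Pi$. The data-free estimator $(r/p)I_p$ already explains an amount $r^2/p$ of $\Pi$. By (3.3), the data can multiply this by at most $d/(d-1)$, all the way up to the threshold. For $\theta>\theta_d$, Theorem 3.1 recovers an arbitrarily large fraction of $\Pi$.

**Remark 3.2 (The degree).** Under the usual correspondence between degree and running time, (3.2) predicts that crossing the threshold takes time exponential in $r$, up to logarithmic factors in the exponent. The condition $r\to\infty$ cannot be dropped, by the rank-one results cited above.

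### 3.3. Proof Sketch of Main Results

Both theorems reduce to the same count. Each term of (3.1) contracts copies of the data along a melonic graph, and there are $a_\ell$ such graphs with $2\ell$ vertices. After debiasing, distinct graphs give asymptotically orthogonal statistics. As a result, $\hat B_k$ has size at least $g_m(\theta_0^2)$ on the signal subspace, while its root-mean-square eigenvalue is only $O(g_m(\theta_0^2)^{1/2})$. Above the threshold this ratio is unbounded, and one spectral step finishes the recovery.

For the lower bound, the cumulants of $\mathcal X$ are sums over all connected colored graphs. There are factorially many of these, but every departure from a melonic graph costs a factor $1/r$. We show that the non-melonic graphs change the order-$\ell$ term by at most $\exp\{C\ell^2/r+C\ell/\sqrt r\}$. Up to degree $cr$, the series $\sum a_\ell\theta^{2\ell}$ therefore controls every polynomial.

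## 4. Applications

### 4.1. Low-rank Tensor Regression

Suppose $y_i=\langle\mathcal A_i,\mathcal X\rangle+\sigma\xi_i$ for $i\le n$, where the entries of the $\mathcal A_i$ and the $\xi_i$ are independent $N(0,1)$ variables. The case $\sigma=0$ is allowed. Put $v^2=\|\mathcal X\|_F^2+\sigma^2$.

**Corollary 4.1.** *Suppose $\sqrt n\,\mathcal X/v\in\mathcal F(\theta,K)$ with $\theta>\theta_d$ and $r=o(p)$. For each $\delta>0$, a polynomial-time estimator satisfies (a) with probability at least $1-\delta$ for large $p$. If $r=o(\sqrt p)$, it also satisfies $\|\hat{\mathcal X}-\mathcal X\|_F=o(\underline\lambda(\mathcal X))$ on that event.*

This is the accuracy that the local convergence theory of [9] asks of an initializer. For $d=3$ and equal singular values, the sample size condition reads

$$n>\frac{2}{3\sqrt3}\,r\,p^{3/2}\Big(1+\frac{\sigma^2}{\|\mathcal X\|_F^2}\Big).$$

### 4.2. Poisson and Binomial Tensor PCA

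Suppose the entries $\mathcal Y_e$ are independent and follow one of two models:

- $\mathrm{Poisson}(\nu\exp(\mathcal X^*_e))$ with $\nu\ge1$. Put $J=\nu$.
- $\mathrm{Binomial}(N,1/(1+\exp(-\mathcal X^*_e)))$ with $N\to\infty$. Put $J=N/4$.

In both cases $J$ is the Fisher information at zero.

**Corollary 4.2.** *Suppose $\sqrt J\,\mathcal X^*\in\mathcal F(\theta,K)$ with $\theta>\theta_d$ and $r=o(p)$, and that $\max_e|\mathcal X^*_e|=o(r^{-1/2}p^{-1/4})$. For each $\delta>0$, a polynomial-time estimator satisfies (a) with probability at least $1-\delta$ for large $p$.*

The entrywise condition holds if $r\le p^{1/2-c}$ and no entry exceeds the root-mean-square entry by more than a factor $p^{o(1)}$. For $d=3$, the corollary needs $J\underline\lambda^2>\frac2{3\sqrt3}p^{3/2}$. The initializers in [9] need $J\gtrsim p$ and $J\underline\lambda^2\gtrsim p^2r$.

## 5. Discussions

We have found the exact point at which Tucker tensor PCA of growing rank becomes tractable, with optimality measured against polynomials of degree up to $cr$. Three limitations remain.

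- The lower bound is proved only for Gaussian tensor PCA. We expect the constant in Section 4 to be sharp as well, but have not proved this.
- We do not know an average-case reduction that extends Theorem 3.2 to all efficient algorithms.
- The constant in the running time grows very quickly as $\theta\downarrow\theta_d$. Algorithm 1 locates the threshold, and a practical version would need further work.

## Appendix A. Proof of Theorem 3.1

The operation count is immediate, since $m$ and $q$ are constants. Below, $C_1$ denotes constants that may also depend on $m,K,\theta$.

**Step 1 (Mean of the weights).** Let $\mathcal T$ have Tucker rank $(r,\dots,r)$, with $\gamma\underline\lambda(\mathcal T)^2\ge z$ and $\bar\lambda(\mathcal T)\le Kp^{d/4}$. Then

$$B_k(\mathcal T)-I_p\succeq0\ \text{ has range inside that of }P_k,\qquad P_kB_k(\mathcal T)P_k\succeq g_m(z)P_k.\tag{A.1}$$

This follows by induction on $t$. If $P_lB_l^{(t)}P_l\succeq g^{(t)}(z)P_l$ for all $l$, then the bracket in (3.1) has the same range as $P_k$. On that range its eigenvalues are at least $z\,g^{(t)}(z)^{d-1}$. The same induction bounds $\|B_k(\mathcal T)\|$ by a polynomial in $K$.

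From now on $\mathcal T=\sqrt{1-4\epsilon}\,\mathcal X$. We may take $z=\theta_0^2$, and we write $\bar g=g_m(\theta_0^2)$. This number can be made arbitrarily large by the choice of $m$.

**Step 2 (Fluctuation of the weights).** For a real polynomial $f$ of degree at most $q$, put

$$\tilde f(\mathcal Y)=\mathbb E_{\mathcal G}f(\mathcal Y+\mathrm i\mathcal G),\qquad V(f)=\sum_{j\ge1}\frac1{j!}\|\nabla^jf(\mathcal T)\|_F^2 .$$

For independent standard normals $Z,G$, the function $\mathbb E_G(Z+\mathrm iG)^j$ is the $j$th Hermite polynomial in $Z$. The powers $(Z+\mathrm iG)^j$ are orthogonal, with squared norms $2^jj!$. Expanding $f$ at $\mathcal T$ therefore gives

$$\mathbb E\tilde f(\mathcal T+\mathcal Z)=f(\mathcal T),\qquad \operatorname{Var}\tilde f(\mathcal T+\mathcal Z)=V(f),\tag{A.2}$$

and $\mathbb E|f(\mathcal T+\mathcal Z+\mathrm i\mathcal G)-f(\mathcal T)|^2\le2^qV(f)$. The average over $2^q$ draws is thus unbiased, with variance at most $2V(f)$.

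Put $\zeta=r^2/p+r/\sqrt p$. By Lemma D.2 and Step 1, for large $p$,

$$\mathbb E\|\hat B_l\|_F^2\le2\bar gp,\qquad \mathbb E\|\hat B_lP_l\|_F^2\le C_1r,\qquad \mathbb E\|P_l(\hat B_l-B_l(\mathcal T))P_l\|_F^2\le C_1\zeta.\tag{A.3}$$

**Step 3 (Subspaces).** Fix $k$ and let $l=k+1$. Write $M=\mathcal M_k(\mathcal X)$, $E_j=\mathcal M_k(\mathcal Z_j)$ and $W=W_k$. Let $W_0$ be $W$ with $\hat B_l$ replaced by $B_l(\mathcal T)$. The matrix in step 3 of the algorithm is $H_0+\Delta_1+\Delta_2$, where $H_0=\epsilon MW_0M^\top$ and $\Delta_1,\Delta_2$ are the symmetric parts of

$$\epsilon M(W-W_0)M^\top+\sqrt\epsilon\,MW(E_2+E_3)^\top\qquad\text{and}\qquad E_2WE_3^\top .$$

By (A.1), $H_0$ has the same range as $P_k$, and $H_0\succeq\eta P_k$ with $\eta=\epsilon\bar g\theta p^{d/2}$.

If a matrix $A$ acts in mode $l$, then

$$\|M(A\otimes I)\|_F\le\bar\lambda\|P_lA\|_F,\qquad \|M(A\otimes I)M^\top\|_F\le\bar\lambda^2\|P_lAP_l\|_F,\tag{A.4}$$

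where $\bar\lambda=\bar\lambda(\mathcal X)$. The matrix $W$ is independent of $E_2$ and $E_3$. Hence (A.3) and $d\ge3$ give

$$\mathbb E\|\Delta_1\|_F\le C_1\big(p^{d/2}\sqrt\zeta+p^{d/4}\sqrt{pr}\big)\le C_1p^{d/2}\sqrt\zeta .$$

For a fixed matrix $A$ and a standard Gaussian matrix $E$ with $p$ rows, Chevet's inequality gives

$$\mathbb E\|AE^\top\|\le C\big(\sqrt p\,\|A\|+\|A\|_F\big).\tag{A.5}$$

Apply this with $A=E_2W$, which has rank at most $p$, and then with $A=W$. Since $\|W\|\le\|\hat B_l\|_F$ and $\|W\|_F=p^{(d-2)/2}\|\hat B_l\|_F$,

$$\mathbb E\|\Delta_2\|\le Cp^{(d-1)/2}\,\mathbb E\|\hat B_l\|_F\le C\sqrt{\bar g}\,p^{d/2}.$$

This last constant does not depend on $m$.

The definition of $\hat P_k$ gives

$$\tfrac\eta2\|\hat P_k-P_k\|_F^2\le\langle H_0,P_k-\hat P_k\rangle\le\big(\|\Delta_1\|_F+\sqrt{2r}\,\|\Delta_2\|\big)\|\hat P_k-P_k\|_F .$$

As $\zeta/r\to0$, we obtain

$$\mathbb E\|\hat P_k-P_k\|_F/\sqrt r\le\frac{C}{\epsilon\theta\sqrt{\bar g}}+o(1).$$

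Choosing $m$ large and applying Markov's inequality proves (a), with failure probability at most $\delta/3$.

If $r=o(\sqrt p)$, then $\zeta\to0$. The Davis–Kahan bound $\|\hat P_k-P_k\|\le2\|\Delta_1+\Delta_2\|/\eta$ then shows in the same way that $\max_k\|\hat P_k-P_k\|\le1/2$, except with probability $\delta/3$.

**Step 4 (Refinement).** Work on this last event. The matrix in step 4 of the algorithm is $A_0+E$, where $A_0=\sqrt\epsilon\,M\bigotimes_{l\ne k}\hat U_l$ has rank $r$ and $E$ is a $p\times r^{d-1}$ standard Gaussian matrix. Weyl's inequality gives $\|(I-\check P_k)A_0\|\le2\|E\|$. Every singular value of $\hat U_l$ restricted to the range of $P_l$ is at least $1/2$. So, with probability $1-o(1)$,

$$\|(I-\check P_k)M\|_F^2\le C\epsilon^{-1}r\|E\|^2\le C\epsilon^{-1}(pr+r^d).$$

Finally,

$$\|\hat{\mathcal X}-\mathcal X\|_F\le\sum_k\|(I-\check P_k)\mathcal M_k(\mathcal X)\|_F+\epsilon^{-1/2}\|\mathcal Z_5\times_1\check P_1\cdots\times_d\check P_d\|_F,$$

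and the square of the last norm is $\chi^2_{r^d}$. This proves (b). $\square$

## Appendix B. Proof of Theorem 3.2

**Step 1 (Cumulant inequality).** We use the following result of Schramm and Wein [18, Theorem 2.2]. Let $\mathcal Y=\mathcal X+\mathcal Z$, where $\mathcal Z$ is standard Gaussian and independent of a pair $(x,\mathcal X)$ with finite moments. Then

$$\mathbb Ex^2-\inf_{\deg f\le D}\mathbb E(f(\mathcal Y)-x)^2\le\sum_{j=0}^D\frac1{j!}\sum_{e_1,\dots,e_j}\kappa(x,\mathcal X_{e_1},\dots,\mathcal X_{e_j})^2,\tag{B.1}$$

where $\kappa$ is the joint cumulant. We sum this over the entries $x$ of $\mathcal X$, or of $\Pi$.

**Step 2 (Cumulants as graphs).** For two pairings $\pi,\pi'$ of $[2\ell]$, let $\mathrm{cyc}(\pi,\pi')$ be the number of cycles in their union. For a tuple of pairings $\boldsymbol\pi=(\pi_1,\dots,\pi_d)$, put

$$\Omega(\boldsymbol\pi)=\sum_{\pi_0:\ \pi_0\cup\pi_1\cup\dots\cup\pi_d\text{ connected}}r^{\sum_k\mathrm{cyc}(\pi_0,\pi_k)} .$$

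A joint cumulant of products of centered Gaussians is the sum over the Wick pairings that connect all the factors. Let $\pi_0$ pair the core entries and let $\pi_k$ pair the entries of $U_k$. Odd cumulants of $\mathcal X$ vanish, and the cumulant tensor of order $2\ell$ is

$$\kappa_{2\ell}=s^{2\ell}p^{-d\ell}\sum_{\boldsymbol\pi}\Omega(\boldsymbol\pi)\,\mathbf 1_{\boldsymbol\pi}.$$

Here $\mathbf 1_{\boldsymbol\pi}(e_1,\dots,e_{2\ell})$ is the indicator that, for each $k$, the mode-$k$ indices agree along $\pi_k$.

We have $\langle\mathbf 1_{\boldsymbol\pi},\mathbf 1_{\boldsymbol\pi'}\rangle=p^{\sum_k\mathrm{cyc}(\pi_k,\pi_k')}$. By (D.2), every row of this Gram matrix has sum at most $p^{d\ell}e^{d\ell^2/p}$. So Lemma D.3 gives, for $\ell\le r$,

$$\frac{\|\kappa_{2\ell}\|_F^2}{(2\ell-1)!}\le\frac{s^{4\ell}p^{-d\ell}e^{d\ell^2/p}}{(2\ell-1)!}\sum_{\boldsymbol\pi}\Omega(\boldsymbol\pi)^2\le r^2a_\ell\theta^{2\ell}L_\ell,\tag{B.2}$$

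where $L_\ell=\exp\{C\ell^2/r+C\ell/\sqrt r\}$. The left side is the term $j=2\ell-1$ of (B.1), summed over the entries of $\mathcal X$.

For $\Pi$, the term $j=0$ is $\|\mathbb E\Pi\|_F^2=r^2/p$, and odd terms vanish. When $j=2\ell\ge2$, the two factors of $U_1$ in $\Pi_{ii'}$ cannot be paired with each other in a connected diagram. They are therefore inserted into an oriented edge of $\pi_1$, which can be chosen in $2\ell$ ways.

This insertion preserves the cycle counts and connectivity, and it multiplies the coefficient by $1/p$. The row sums of the Gram matrix are now at most $p^{d\ell+1}e^{d(\ell+1)^2/p}$. Hence the term $j=2\ell$ is at most

$$\frac{2\ell\,s^{4\ell}p^{-d\ell-1}e^{d(\ell+1)^2/p}}{(2\ell)!}\sum_{\boldsymbol\pi}\Omega(\boldsymbol\pi)^2\le\frac{r^2}p\,a_\ell\theta^{2\ell}L_\ell.\tag{B.3}$$

**Step 3 (Summation).** For $\ell\le cr$,

$$a_\ell\theta^{2\ell}L_\ell\le\big[(\theta/\theta_d)^2e^{Cc+C/\sqrt r}\big]^\ell .$$

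If $c$ is small, this decays geometrically for large $r$. Also $L_\ell\to1$ for each fixed $\ell$. Dominated convergence in (B.2) and (B.3) proves (3.2) and (3.3).

**Step 4 (Equality).** Fix $m$, take $\gamma=\theta p^{-d/2}$, and let $f=\tilde B_1(\mathcal Y)$ as in (A.2). This is a polynomial of constant degree.

Conditionally on $\mathcal X$, its mean is the positive semidefinite matrix $B_1(\mathcal X)$. By (A.1) and Section 2.2,

$$\mathbb E\langle f,\Pi\rangle\ge\big(g_m(\theta^2)-o(1)\big)r.$$

The ratio $\bar\lambda(\mathcal X)/p^{d/4}$ has bounded moments of every order. So Lemma D.2 and Step 1 of Appendix A give

$$\mathbb E\|f\|_F^2\le g_m(\theta^2)p+O(r).$$

The best scalar multiple of $f$ thus lowers the risk by at least $(g_m(\theta^2)-o(1))r^2/p$. Letting $m\to\infty$ completes the proof. $\square$

## Appendix C. Proofs of the Corollaries

### C.1. Proof of Corollary 4.1

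Given $y$, the tensor $\bar{\mathcal Y}=\sum_iy_i\mathcal A_i/\|y\|$ is Gaussian with mean $\|y\|\mathcal X/v^2$ and covariance $I-\mathcal X\mathcal X^\top/v^2$. Here tensors are viewed as vectors. Moreover, $\|y\|^2/(nv^2)=1+O_P(n^{-1/2})$.

Fix $\epsilon'>0$ with $(1-\epsilon')\theta>\theta_d$. Let $\mathcal Y=\sqrt{1-\epsilon'}\,\bar{\mathcal Y}+\sqrt{\epsilon'}\,\mathcal G$ for a fresh Gaussian tensor $\mathcal G$. Its covariance differs from the identity in one direction only, where the variance lies in $[\epsilon',1]$. Its density is therefore at most $1/\sqrt{\epsilon'}$ times the density of a Gaussian with the same mean and identity covariance.

Apply Theorem 3.1 conditionally on $y$, with a threshold parameter in $(\theta_d,(1-\epsilon')\theta)$ and tolerance $\delta\sqrt{\epsilon'}/2$. This proves (a).

For the last claim, multiply the output by $\|y\|/(n\sqrt{1-\epsilon'})$. By (b), the squared error is $O(v^2(pr+r^d)/n)$. This is $o(\underline\lambda(\mathcal X)^2)$, because $v^2/n\le\underline\lambda(\mathcal X)^2/(\theta p^{d/2})$ and $r=o(\sqrt p)$. $\square$

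### C.2. Proof of Corollary 4.2

We use steps 1–3 of Algorithm 1, with two changes.

*Splitting.* Form three independent copies by Poisson thinning, or by dividing the $N$ trials at random. Give them fractions $w_1\ge1-4\epsilon$ and $w_2=w_3=\epsilon+o(1)$. Center and scale each copy by its mean and standard deviation under $\mathcal X^*=0$.

With $\mathcal X=\sqrt J\mathcal X^*$, copy $j$ then has mean $\sqrt{w_j}(\mathcal X+\mathcal R)$, where $|\mathcal R_e|\le C|\mathcal X_e^*||\mathcal X_e|$. Hence $\|\mathcal R\|_F=o(p^{(d-1)/4})$. The noise entries are independent and centered. Their variances are at most $1+o(1)$, and their fifth absolute moments are bounded in terms of $\epsilon$.

*Weights.* Let $\hat B_k$ be the unbiased estimator of $B_k(\mathcal T')$, where $\mathcal T'=\sqrt{w_1}(\mathcal X+\mathcal R)$, obtained by estimating each monomial with falling factorials. It is computable in polynomial time.

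For a polynomial $f$ of constant degree, this estimator has variance

$$\sum_{\alpha\ne0}\frac{(\partial^\alpha f(\mathcal T'))^2}{\alpha!}\prod_e c_{\alpha_e}v_e^{\alpha_e}$$

(see [17]). Here $v_e$ is the variance of entry $e$. In the Poisson model $c_j=1$, and with $N'$ binomial trials $c_j=\prod_{i<j}(1-i/N')^{-1}$. The variance is therefore at most $(1+o(1))V(f)$, with $V$ evaluated at $\mathcal T'$.

Lemma D.2 applies to $\mathcal T'$. Induction in (3.1), using (A.4) and $\sqrt\gamma\|\mathcal R\|_F\to0$, gives $\|B_k(\mathcal T')-B_k(\sqrt{w_1}\mathcal X)\|_F=o(1)$. Thus (A.3) holds with $\zeta+o(1)$ in place of $\zeta$.

*Subspaces.* Inequality (A.5) holds for independent centered entries with bounded fifth moments [21, Theorem 1.1 and the remarks following it]. Its constant now depends on $\epsilon$, but not on $m$.

With $R=\mathcal M_k(\mathcal R)$, Step 3 of Appendix A acquires three kinds of additional terms. By (A.3) and (A.4),

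$$\|RWM^\top\|_F=o_P(p^{d/2}\sqrt r),\qquad \|RWR^\top\|_F\le\|R\|_F^2\|\hat B_l\|_F=o_P(p^{d/2}),$$

$$\|RWE_j^\top\|_F=O_P\big(\sqrt p\,\|R\|_F\|\hat B_l\|_F\big)=o_P(p^{d/2}).$$

All of them can be absorbed into $\Delta_1$, and (a) follows as before. $\square$

## Appendix D. Technical Lemmas

A *colored graph* is a $d$-regular multigraph with one edge of each color $1,\dots,d$ at every vertex. Place a copy of $\mathcal T$ at each vertex of such a graph $\Gamma$, and contract mode $k$ along the edges of color $k$. Call the resulting number $\Gamma(\mathcal T)$.

**Lemma D.1.** *A connected colored graph $\Gamma$ on $u$ vertices has no bridge and no cut vertex, and*

$$|\Gamma(\mathcal T)|\le\|\mathcal T\|_F^2\,\bar\lambda(\mathcal T)^{u-2}.$$

*The bound remains valid if orthogonal projectors are inserted on edges.*

*Proof.* Any two edges at a vertex lie on a common two-colored cycle, which proves the first claim. By the $st$-numbering theorem for 2-connected graphs [13], the vertices can be ordered so that each one, except the first and last, has both an earlier and a later neighbor.

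Contract in this order. The first and last vertices act as vectors of norm $\|\mathcal T\|_F$. Every other vertex acts as a flattening of $\mathcal T$ tensored with an identity. Projectors do not increase norms. $\square$

For a matrix polynomial, let $V$ denote the sum over its entries of the quantity defined in Step 2 of Appendix A.

**Lemma D.2.** *Let $\gamma=\theta_0p^{-d/2}$ and $1\le r\le p$. Suppose $\bar\lambda(\mathcal T)\le Kp^{d/4}$ and $\|\mathcal T\|_F^2\le K^2rp^{d/2}$, with $K\geq1$. For every orthogonal projector $P$ of rank $r$,*

$$V(B_k)\le\big(g_m(\theta_0^2)-1\big)p+C_1r,\qquad V(B_kP)\le C_1r,\qquad V(PB_kP)\le C_1\Big(\frac{r^2}p+\frac r{\sqrt p}\Big).$$

*Here $C_1$ is a polynomial in $K$ whose coefficients depend on $d,m,\theta_0$.*

*Proof.* **Diagrams.** A *string* of color $k$ is a possibly empty sequence of *beads*, joined in order by edges of color $k$. A bead consists of a left vertex, a right vertex, and a string from one to the other in each color $l\ne k$. An empty string is a single edge. A *diagram* is a string of color $k$ running between a left and a right *terminal*.

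Let $|\tau|$ be the total number of beads in a diagram $\tau$. Then $\tau$ has $2|\tau|$ vertices and $d|\tau|+1$ edges. Contracting $\mathcal T$ along $\tau$ gives a matrix $f_\tau(\mathcal T)$. Expanding (3.1) and its scalar analogue yields

$$B_k=\sum_\tau\gamma^{|\tau|}f_\tau,\qquad g_m(z)=\sum_\tau z^{|\tau|},$$

both over the same finite set of diagrams.

We claim that distinct diagrams are not isomorphic as colored graphs with fixed terminals. Vertices of different beads share at most one edge. Since $d-1\ge2$, the pairs of vertices joined by $d-1$ edges are exactly the innermost beads. Remove one such bead and use induction. Also, by connectedness, the only automorphism fixing the terminals is the identity.

**Matchings.** Let $Q,Q'\in\{I_p,P\}$. By the product rule, $V(QB_kQ')$ is a sum over pairs $\tau,\tau'$ and nonempty partial matchings between their vertices. Unmatched vertices carry $\mathcal T$. At a matched pair, the edges of equal color are spliced together. The two left terminals are spliced through $Q$, and the two right terminals through $Q'$.

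Call each splice a *junction*. The edges then form closed loops and open paths, each alternating between $\tau$ and $\tau'$. The open paths are the edges of a colored graph on the unmatched vertices. For a connected component $\Gamma$ of that graph, let $x(\Gamma)$ be the number of junctions on its paths.

Let $b=d(|\tau|+|\tau'|)+2$ be the total number of edges. The coefficient of the term is

$$\gamma^{|\tau|+|\tau'|}=\theta_0^{|\tau|+|\tau'|}\;p\cdot p^{-b/2}.$$

Assign a factor $p^{-1/2}$ to each edge. A component with $u$ vertices uses $du/2+x(\Gamma)$ edges. By Lemma D.1, each term is at most $C_1p$ times the product of the following factors:

$$\begin{cases}p^{1-h/2}&\text{for a loop of length }h\text{ that avoids }P,\\ rp^{-h/2}&\text{for a loop of length }h\text{ through }P,\\ rp^{-x(\Gamma)/2}&\text{for a component }\Gamma.\end{cases}\tag{D.1}$$

Loop lengths are even and at least two. We also have $x(\Gamma)\ge2$. To see this, suppose $\Gamma$ meets $\tau$ in a nonempty set $A$. This is a proper subset of the vertices of $\tau$, because the matching is nonempty. Joining the two terminal edges of $\tau$ gives a connected colored graph, which has no bridge. So at least two edges of $\tau$ lead from $A$ to a matched vertex or a terminal, and they give two distinct junctions.

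Thus every factor in (D.1) is at most one. Components and loops through $P$ contribute at most $r/p$.

**The three bounds.** For $Q=Q'=I_p$, a term is at most $C_1r$ unless there are no components and all loops have length two. In that case the matching is an isomorphism, so $\tau=\tau'$ and the term equals $\theta_0^{2|\tau|}p$. Summing over nonempty $\tau$ proves the first bound.

If $Q'=P$, its junction lies on a loop or in a component. This supplies a factor $r/p$ and proves the second bound.

If $Q=Q'=P$, there are three cases.

- The two terminal junctions lie in different loops or components. The term is then at most $C_1r^2/p$.
- They lie on one loop. That loop has length at least four, so the term is at most $C_1r/p$.
- They lie in one component $\Gamma$. If $x(\Gamma)=2$, then $\Gamma$ meets $\tau$ and has no edge to a matched vertex. By connectedness it contains every vertex of $\tau$, which is impossible. So $x(\Gamma)\ge3$, and the term is at most $C_1r/\sqrt p$. $\square$

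**Lemma D.3.** *For $1\le\ell\le r$,*

$$\sum_{\boldsymbol\pi}\Omega(\boldsymbol\pi)^2\le(2\ell-1)!\,a_\ell\,r^{2(d-1)\ell+2}\exp\{C\ell^2/r+C\ell/\sqrt r\}.$$

*Proof.* All terms are nonnegative, so it suffices to bound $\sum\Omega$ and $\max\Omega$ separately.

**The sum.** Fix $\pi_0$ and number its pairs $1,\dots,\ell$. Any pairing $\pi$ can be built in a unique way by adding these pairs in order. Pair $j$ either starts a new cycle, or is inserted into the current $\pi$-edge next to one of the $2(j-1)$ earlier points. In the second case we record a *link* from pair $j$ to that point.

The cycles of $\pi_0\cup\pi$ are the connected components of the links, and $\mathrm{cyc}(\pi_0,\pi)$ equals $\ell$ minus the number of links. In particular,

$$\sum_\pi y^{\mathrm{cyc}(\pi_0,\pi)}=\prod_{j=0}^{\ell-1}(y+2j)\le y^\ell e^{\ell^2/y}\qquad(y>0).\tag{D.2}$$

A tuple $\boldsymbol\pi$ is thus a set of colored links, with at most one link of each color leaving each pair. Its weight is $r^{d\ell}r^{-\#\text{links}}$.

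A connected set of links contains a spanning tree, which is itself a valid set of links. By (D.2), summing over all ways of adding further links multiplies the weight of that tree by at most $e^{d\ell^2/r}$.

It remains to count the trees. Root a tree at pair 1. In each of the $d$ colors, the cycle through the root is a sequence of other pairs, each with two possible orientations. Each of those pairs carries such sequences in its remaining $d-1$ colors. Apart from the orientations, the exponential generating function of a sequence solves $g=1/(1-zg^{d-1})$. The number of trees is therefore

$$2^{\ell-1}(\ell-1)!\,[z^{\ell-1}]g^d=2^{\ell-1}(\ell-1)!\,a_\ell .$$

Multiplying by the $(2\ell-1)!!$ choices of $\pi_0$ gives

$$\sum_{\boldsymbol\pi}\Omega(\boldsymbol\pi)\le(2\ell-1)!\,a_\ell\,r^{(d-1)\ell+1}e^{d\ell^2/r}.\tag{D.3}$$

**The maximum.** Each flattening of the Gaussian core $\mathcal S$ has expected norm at most $r^{(d-1)/2}+r^{1/2}$. Gaussian concentration gives, for $j\le r$,

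$$\big(\mathbb E\bar\lambda(\mathcal S)^{2j}\big)^{1/2j}\le\Lambda:=r^{(d-1)/2}(1+Cr^{-1/2}).$$

By Lemma D.1, every connected colored graph $\Gamma$ on $2j\le 2r$ vertices therefore satisfies $\mathbb E\Gamma(\mathcal S)\le r\Lambda^{2j}$.

View $\boldsymbol\pi$ as a colored graph, and suppose it has $h+1$ components. Every $\pi_0$ counted in $\Omega(\boldsymbol\pi)$ contains $h$ pairs that join these components in a tree. There are at most $(2\ell^2)^h/h!$ such sets of pairs.

Fix one such set. Delete its pairs one at a time, splicing the edges of equal color. Each deletion merges two components and creates no loop. The merged graph is connected, since there are no cut vertices. The result is a connected colored graph $\Gamma$ on $2(\ell-h)$ vertices.

Splicing preserves the cycle counts. By Wick's formula, the sum over all $\pi_0$ containing the fixed set equals $\mathbb E\Gamma(\mathcal S)$. Hence

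$$\Omega(\boldsymbol\pi)\le\frac{(2\ell^2)^h}{h!}\,r\Lambda^{2(\ell-h)}\le r\Lambda^{2\ell}e^{2\ell^2/\Lambda^2}\le r^{(d-1)\ell+1}e^{C\ell/\sqrt r+C\ell^2/r}.$$

Multiplying this by (D.3) proves the lemma. $\square$

## References

[1] G. Ben Arous, D. Z. Huang and J. Huang. Long random matrices and tensor unfolding. *Ann. Appl. Probab.*, 2023.

[2] V. Bonzom, R. Gurau, A. Riello and V. Rivasseau. Critical behavior of colored tensor models in the large N limit. *Nuclear Phys. B*, 2011.

[3] R.-D. Buhai, J.-T. Hsieh, A. Jain and P. K. Kothari. The quasi-polynomial low-degree conjecture is false. *FOCS*, 2025.

[4] S. Chevet. Séries de variables aléatoires gaussiennes à valeurs dans $E\hat\otimes_\varepsilon F$. *Séminaire sur la Géométrie des Espaces de Banach*, 1977–78.

[5] C. Davis and W. M. Kahan. The rotation of eigenvectors by a perturbation. III. *SIAM J. Numer. Anal.*, 1970.

[6] D. Fu and Y. Sohn. Low-degree estimation thresholds in planted hypergraphs and tensor PCA. arXiv:2605.30113, 2026.

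[7] R. L. Graham, D. E. Knuth and O. Patashnik. *Concrete Mathematics*, 2nd ed. Addison-Wesley, 1994.

[8] R. Gurau. On the generalization of the Wigner semicircle law to real symmetric tensors. Preprint, 2020.

[9] R. Han, R. Willett and A. R. Zhang. An optimal statistical and computational framework for generalized tensor estimation. *Ann. Statist.*, 2022. arXiv:2002.11255.

[10] P. K. Kothari and J. Xu. Smooth trade-off for tensor PCA via sharp bounds for Kikuchi matrices. Preprint, 2025.

[11] D. Kunisky, C. Moore and A. S. Wein. Tensor cumulants for statistical inference on invariant distributions. *FOCS*, 2024.

[12] H. Lebeau, F. Chatelain and R. Couillet. A random matrix approach to low-multilinear-rank tensor approximation. *J. Mach. Learn. Res.*, 2025.

[13] A. Lempel, S. Even and I. Cederbaum. An algorithm for planarity testing of graphs. *Theory of Graphs*, 1967.

[14] Z. Li. A smooth computational transition in tensor PCA. Preprint, 2025.

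[15] Y. Luo and A. R. Zhang. Tensor-on-tensor regression: Riemannian optimization, over-parameterization, statistical-computational gap, and their interplay. *Ann. Statist.*, 2024. arXiv:2206.08756.

[16] J. A. Mingo and R. Speicher. Sharp bounds for sums associated to graphs of matrices. *J. Funct. Anal.*, 2012.

[17] C. N. Morris. Natural exponential families with quadratic variance functions: statistical theory. *Ann. Statist.*, 1983.

[18] T. Schramm and A. S. Wein. Computational barriers to estimation from low-degree polynomials. *Ann. Statist.*, 2022. arXiv:2008.02269.

[19] Y. Sohn and A. S. Wein. Sharp phase transitions in estimation with low-degree polynomials. *STOC*, 2025.

[20] L. A. Stefanski. Unbiased estimation of a nonlinear function of a normal mean with application to measurement error models. *Comm. Statist. Theory Methods*, 1989.

[21] R. Vershynin. Spectral norm of products of random and deterministic matrices. *Probab. Theory Related Fields*, 2011.

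[22] A. S. Wein, A. El Alaoui and C. Moore. The Kikuchi hierarchy and tensor PCA. *FOCS*, 2019.

[23] A. Zhang and D. Xia. Tensor SVD: statistical and computational limits. *IEEE Trans. Inform. Theory*, 2018.
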